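\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Skein valued gluing of the topological vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the skein valued count of holomorphic curves in a smooth semi-projective toric Calabi-Yau 3-fold, with boundary on any number of toric Lagrangians placed on bounded or unbounded legs. Compact divisors are allowed. The count is given by the gluing rule of Aganagic, Klemm, Mari\~no and Vafa, with the composite basis of the HOMFLYPT skein of the solid torus inserted at the Lagrangians. A holomorphic 2-form pushes all curves onto the toric 1-skeleton. Stretching the skeleton at a Lagrangian then gives the count up to lower order terms, and comparing two framings shows that these terms vanish.
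\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The topological vertex \cite{AKMV} is a prescription for the open string partition function of a toric Calabi-Yau 3-fold. It has two ingredients. The first is a function of three partitions, which we use in the form given in \cite{ORV}:
\begin{equation}\label{eq:C}
\mathcal{C}_{\lambda_1,\lambda_2,\lambda_3}= q^{(\kappa(\lambda_2)+\kappa(\lambda_3))/2}\, s_{\lambda_2^t}(q^\rho)\sum_\eta s_{\lambda_3^t/\eta}(q^{\lambda_2+\rho})\,s_{\lambda_1/\eta}(q^{\lambda_2^t+\rho}).
\end{equation}
Here $\rho=(-\frac12,-\frac32,\dots)$ and $\kappa(\lambda)=2\sum_{(i,j)\in\lambda}(j-i)$. The second is a rule for gluing copies of this function along the edges of the toric diagram. We put
\[
\cT_{\lambda_1,\lambda_2,\lambda_3}=(-1)^{|\lambda_1|+|\lambda_2|+|\lambda_3|}\,\mathcal{C}_{\lambda_1^t,\lambda_2^t,\lambda_3^t}.
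\]

The first ingredient is known to count curves. Ekholm and Shende \cite{SoB,ghost,bare} defined a count $\sZ_{X,L}$ of holomorphic curves of all genera in a Calabi-Yau 3-fold $X$ with boundary on a Lagrangian $L$, with values in the HOMFLYPT skein module of $L$. For three toric Lagrangians, one on each leg of $\C^3$ and at any distances from the origin, Ekholm, Longhi and Shende \cite[Corollary 4]{ELS} proved that
\begin{equation}\label{eq:ELS}
\sZ_{\C^3,L_1,L_2,L_3}=\sum \cT_{\lambda_1,\lambda_2,\lambda_3}\,\sW_{\lambda_1,\emptyset}\otimes\sW_{\lambda_2,\emptyset}\otimes\sW_{\lambda_3,\emptyset},
\end{equation}
where $\sW_{\lambda,\bar\mu}$ is the Hadji-Morton basis of the skein of the solid torus. They did so by solving operator equations which come from curves at infinity, a method used earlier in \cite{unknot,ELN}. Hu and Shende \cite{HS} found and solved the operator equation for one Lagrangian on an unbounded leg of a toric $X$ without compact divisors. Gupta and Longhi \cite{GL} have rewritten the vertex in terms of finitely many disks and annuli.

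The gluing rule has been established for invariants defined by torus localization \cite{LLLZ,MOOP}; see \cite{FLYZ} for such invariants with several Lagrangians. Those arguments do not apply to $\sZ_{X,L}$, because the perturbations which define it break the torus symmetry. A degeneration formula for skein valued counts is expected \cite{Parker}, but we know of no proof. In this article we prove the gluing rule for $\sZ_{X,L}$, for all semi-projective toric $X$ and any number of toric Lagrangians.

Let us describe the geometry. Let $X$ be a smooth semi-projective toric Calabi-Yau 3-fold, and $T$ the 2-torus which preserves its holomorphic volume form. The critical values of the moment map $\Phi\colon X\to\ft^*$ form a planar trivalent graph $\Gamma$. Each vertex has a chart $\C^3$, and the functions $z_1z_2z_3$ in these charts glue to a function $w\colon X\to\C$. Fix distinct points $r_1,\dots,r_N$ in the interiors of edges of $\Gamma$, and phases $\vartheta_i$. The toric Lagrangians, or \emph{branes}, of \cite{AV} are
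\[
L_i=\{\Phi=r_i,\ w\in e^{i\vartheta_i}\R_{\ge0}\}\approx S^1\times\R^2,\qquad L=L_1\sqcup\dots\sqcup L_N .
\]
We call the circle $L_i\cap\{w=0\}$ the \emph{core} of $L_i$.

Orient the 3-torus acting on $X$. In each chart, order the coordinates so that the generators $\nu_1,\nu_2,\nu_3$ of their rotations form a positive basis. To the edge along the $z_k$-axis, the chart assigns the meridian and longitude
\[
m=\nu_{k+1}-\nu_{k+2},\qquad l=\nu_k-\nu_{k+2}\qquad\text{in } H_1(T),
\]
with indices modulo $3$. These are the choices of \cite{ELS}. Now direct the edges of $\Gamma$, the unbounded ones away from their vertex. Give each brane the meridian, longitude, orientation and spin structure which \cite{ELS} uses, in the chart at the initial vertex of its edge. On a bounded edge, the chart at the final vertex assigns $(-m,-l-nm)$ for some integer $n$. The corresponding curve then has normal bundle $\mathcal{O}(n-1)\oplus\mathcal{O}(-n-1)$.

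The points $r_i$ divide the edges into \emph{segments}. Write $e_i^-$ and $e_i^+$ for the segments before and after $r_i$. Over each bounded segment $e$ lies an invariant holomorphic sphere, disk or annulus $\Sigma_e$. Let $\Sigma$ be the union of the $\Sigma_e$ and the fixed points. Let $x_e$ be the monomial with which $\Sigma_e$ is weighted when its boundary is framed by the longitudes. It records the class $[\Sigma_e]\in H_2(X,L)$ and the linking with $L$; see \eqref{eq:x}.

A \emph{coloring} assigns a partition $\lambda_e$ to each segment, with $\lambda_e=\emptyset$ if $e$ is unbounded. For a vertex $v$, let $\cT_v$ be the value of $\cT$ on the three adjacent segments in their order, where we insert $\lambda_e$ if $e$ leaves $v$ and $\lambda_e^t$ if $e$ enters $v$. Put
\[
\mathcal{F}_e=(-1)^{(n+1)|\lambda_e|}\,q^{-n\kappa(\lambda_e)/2}
\]
if $e$ is the last segment of a bounded edge with integer $n$, and $\mathcal{F}_e=1$ otherwise.

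\begin{theorem}\label{t:main}
For every smooth semi-projective toric Calabi-Yau 3-fold $X$ and every union $L$ of toric branes,
\begin{equation}\label{eq:main}
\sZ_{X,L}=\sum_{\mathrm{colorings}}\ \prod_v\cT_v\ \prod_e\mathcal{F}_e\,x_e^{|\lambda_e|}\ \bigotimes_{i=1}^N(-1)^{|\lambda_{e_i^+}|}\;\sW_{\lambda_{e_i^-},\,\overline{\lambda^t_{e_i^+}}}.
\end{equation}
\end{theorem}

The left hand side needs a word of explanation. If no two unbounded edges of $\Gamma$ point in the same direction, it is the count for the toric complex structure, with any pairwise distinct phases. Otherwise closed curves escape to infinity, and the toric complex structure does not define a count. We then use the deformation in Theorem \ref{t:local}(a) below.

For example, let $X$ be local $\mathbb{P}^2$ with one brane on a bounded edge. Direct the triangle so that $n=2$ on each side, and number its four segments $0,1,2,3$, with the brane between $0$ and $1$. Then $\sZ_{X,L}$ equals
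\[
\sum\cT_{\lambda_0,\lambda_3^t,\emptyset}\,\cT_{\lambda_2,\lambda_1^t,\emptyset}\,\cT_{\lambda_3,\lambda_2^t,\emptyset}\,(-1)^{|\lambda_2|+|\lambda_3|}\,q^{-\kappa(\lambda_1)-\kappa(\lambda_2)-\kappa(\lambda_3)}\prod_{j=0}^3x_j^{|\lambda_j|}\ \sW_{\lambda_0,\overline{\lambda_1^t}}.
\]
To our knowledge, \eqref{eq:main} with $N>0$ was not known for any $X$ which contains a compact divisor. The theorem also covers the three configurations in $\C^3$ for which formulas of this shape are stated without proof in \cite[Appendix B]{ELS}. For $N=0$ it is the closed string formula, so in view of \cite{LLLZ,MOOP,bare} only the proof is new in that case. We do not construct operators annihilating $\sZ_{X,L}$.

The proof has three steps. When every edge carries a brane, the cores cut $\Sigma$ into \emph{pieces} $\pi$: a union of three disks for each vertex, and an annulus for each segment between two branes. The first step moves all curves into $\Sigma$.

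\begin{theorem}\label{t:local}
$\quad$
\begin{itemize}
\item[(a)] Let all phases be zero. There is a deformation of the toric K\"ahler structure after which every holomorphic curve lies in $\Sigma$. The resulting count is the specialization of a series $\sZ(\Sigma)$ in independent variables $x_e$. The same construction near a piece $\pi$ gives a series $\sZ(\pi)$. These series depend only on the equivariant symplectic germ of $(X,L)$ along $\Sigma$ or $\pi$, with its orientations, spin structures and longitudes.
\item[(b)] Suppose that no two unbounded edges point in the same direction and that the phases are distinct. Then the toric complex structure has compact moduli spaces, and gives the same count as in $(a)$.
\end{itemize}
\end{theorem}

The deformation is a version of the one which Lee and Parker \cite{LP} associate to a holomorphic 2-form (see \cite{KL} for its algebraic counterpart). Our 2-form is the contraction of the volume form with an irrational element of $\ft$.

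The second step compares $\sZ(\Sigma)$ with the product of the $\sZ(\pi)$ in the skein algebra of the solid tori. Let $\kk=\Q(\!(z)\!)$, where $z=q^{1/2}-q^{-1/2}$. It is essential that $\kk$ does not contain the framing variables $a_i$. For a degree $d=(d_e)$, write $d_i^\pm$ for its values on $e_i^\pm$, and use a subscript $d$ for the coefficient of $\prod x_e^{d_e}$. Let $V_d$ be the $\kk$-span of the elements
\[
\bigotimes_i\sW_{\lambda_i,\bar\mu_i},\qquad |\lambda_i|=d_i^--t_i,\quad|\mu_i|=d_i^+-t_i,\quad t_i\ge0.
\]
Split it as $V_d^{\mathrm{top}}\oplus V_d^{\mathrm{low}}$, where $V_d^{\mathrm{top}}$ is spanned by the elements with all $t_i=0$ and $V_d^{\mathrm{low}}$ by the others.

\begin{proposition}\label{p:leading}
Suppose that every edge carries a brane, and choose arbitrary longitudes.
\begin{itemize}
\item[(a)] $\sZ(\pi)_d$ is a $\kk$-linear combination of tensor products whose factor on $L_i$ is some $\sW_{\lambda,\emptyset}$ with $|\lambda|=d_i^-$ if $\pi$ contains $\Sigma_{e_i^-}$, and some $\sW_{\emptyset,\bar\mu}$ with $|\mu|=d_i^+$ if $\pi$ contains $\Sigma_{e_i^+}$.
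\item[(b)] $\sZ(\Sigma)_d-\big(\prod_\pi\sZ(\pi)\big)_d\in V_d^{\mathrm{low}}$.
\end{itemize}
\end{proposition}

We prove this by stretching $\Sigma$ along the cores. The dimension count in the limit is that of the symplectic sum formula \cite{IP,IPsum}, and stretching was used to control boundaries and linking numbers already in \cite{SoB}. The terms in $V_d^{\mathrm{low}}$ come from curves which pass through a neck. Counting them directly would require a gluing theorem for multiple covers. The third step avoids this: Proposition \ref{p:leading} holds for every longitude, and that alone determines these terms.

\begin{theorem}\label{t:glue}
Suppose that every edge carries a brane. Then $\sZ(\Sigma)$ is obtained from $\prod_\pi\sZ(\pi)$ by replacing, on each brane, every product $\sW_{\lambda,\emptyset}\sW_{\emptyset,\bar\mu}$ by $\sW_{\lambda,\bar\mu}$.
\end{theorem}

This replacement is the operation $\odot$ of \cite[Appendix B]{ELS}. Theorem \ref{t:main} follows from Theorems \ref{t:local} and \ref{t:glue} together with \eqref{eq:ELS}.

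\section{Skeins, counts and linking}

In this section we collect the results from the literature which we use, and fix coordinates.

\subsection{The skein of the solid torus}\label{s:skein}
We use the skein relations of \cite{ELS}: the two crossings differ by $z$ times the smoothing, a positive twist is $a$, and the unknot is $(a-a^{-1})/z$. Each $L_i$ has its own variable $a_i$. Let $\Sk^\circ\subset\Sk(L)$ be the $\Q[a_i^{\pm1},z]$-span of links. Counts take values in the $z$-adic completion $\widehat{\Sk}$ of $\Sk^\circ$, with $z$ inverted. This is a Hausdorff topological vector space over $\kk\supset\Q(q^{1/2})$, so its finite dimensional subspaces are closed.

A meridian and longitude $(m,l)$ make the skein of a solid torus a commutative algebra, and determine its basis $\sW_{\lambda,\bar\mu}$. We need the following facts \cite{HM,MoSa,CZ}. The formula in (S2) is Koike's expansion \cite{Koike} of the determinant in \cite{HM}.
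\begin{itemize}
\item[(S1)] The $\sW_{\lambda,\emptyset}$ multiply like Schur functions. A closed braid with $j$ strands, oriented along $l$ and with blackboard framing, is a $\Q(q^{1/2})$-linear combination of those with $|\lambda|=j$. Replacing $(m,l)$ by $(-m,-l)$ exchanges $\sW_{\lambda,\emptyset}$ and $\sW_{\emptyset,\bar\lambda}$.
\item[(S2)] $\sW_{\lambda,\bar\mu}=\sum_\eta(-1)^{|\eta|}\,\sW_{\lambda/\eta,\emptyset}\,\sW_{\emptyset,\overline{\mu/\eta^t}}$. Hence $\sW_{\lambda,\emptyset}\sW_{\emptyset,\bar\mu}-\sW_{\lambda,\bar\mu}$ is an integer combination of elements $\sW_{\lambda',\bar\mu'}$ with $|\lambda|-|\lambda'|=|\mu|-|\mu'|>0$.
\item[(S3)] The basis element $\sW_{\lambda,\bar\mu}$ for $(m,l+m)$ is $a^{|\lambda|+|\mu|}q^{(\kappa(\lambda)+\kappa(\mu))/2}$ times the one for $(m,l)$.
\end{itemize}

The products of monomials in the $a_i$ with the elements $\bigotimes_i\sW_{\lambda_i,\bar\mu_i}$ remain linearly independent over $\kk$ in $\widehat{\Sk}$. Indeed, links have coefficients in $\Q[a_i^{\pm1},z,(a_i-a_i^{-1})/z]$ with respect to Turaev's basis \cite{Turaev}. So the substitutions $a_i=q^{k_i/2}$, $k_i\in\Z$, extend continuously to $\widehat{\Sk}$, and they detect Laurent polynomials in the $a_i$.

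Setting $a=1$, the empty link to $1$, and all other links to $0$ respects the skein relations. Call this map $\mathrm{fg}$. By (S2),
\begin{equation}\label{eq:fg}
\mathrm{fg}(\sW_{\lambda,\bar\mu})=(-1)^{|\lambda|}\,\delta_{\mu,\lambda^t}.
\end{equation}

\subsection{Curve counts}
Let $J$ be compatible with the symplectic form. \emph{Linking data} consist of a vector field $\xi$ on $L$ and 4-chains with boundaries $2L_i$, which leave $L_i$ in the directions $\pm J\xi$. They define a framing of $\partial u$ and linking numbers $\lk(u,L_i)$ for a curve $u\colon(S,\partial S)\to(X,L)$ \cite[Section 2]{SoB}. Put
\[
\operatorname{wt}(u)=\prod_ia_i^{\lk(u,L_i)}\,\langle\partial u\rangle\in\Sk(L).
\]
Fix a class and a bound $-\chi(S)\le k$, and assume that the moduli spaces are compact. By \cite[Theorem 1.1]{bare} there are multivalued perturbations of the Cauchy-Riemann equation, vanishing on components of zero area and near $L$, whose \emph{bare} solutions form a finite set of embedded curves with rational weights. Bare means that no component has zero area. The weighted sum of $z^{-\chi(S)}\operatorname{wt}(u)$ is invariant modulo $z^{k+1}\Sk^\circ$ \cite{SoB,bare}; see \cite{Parker} for the signs. The limit $k\to\infty$ is the coefficient of $Q^{[u]}$ in $\sZ_{X,L}$. Domains may be disconnected.

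We use this theory in a local form. We always fix bounds on area and topological type, large enough to include all components of the curves which contribute to a given coefficient modulo $z^{k+1}$. A \emph{curve} will mean a stable holomorphic map within these bounds, nonconstant on each connected component. Call a compact set $K$ \emph{isolating} if every curve in $K$ lies in its interior. By Gromov compactness this is an open condition on $J$. The curves in $K$ then form a compact open part of the moduli space, preserved by resolving and by forming nodes. The perturbations are constructed in a neighborhood of the moduli space, so they define a count $\sZ(K)$ with the following properties. (Compare the use of locality in \cite{colored,ELPS} and \cite[Appendix B]{ELS}.)
\begin{itemize}
\item[(C1)] $\sZ(K)$ depends only on the data near the curves in $K$. It is constant in families $(\omega_t,J_t)$ for which $K$ stays isolating, $L$ stays Lagrangian and the periods on $H_2(X,L)$ are fixed. (Moser's argument near $K$ reduces this to constant $\omega$.)
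\item[(C2)] Keeping fixed the neighborhood of $L$ where it vanishes, one can take the perturbation so small that all solutions are as close as we wish to curves.
\item[(C3)] For disjoint isolating sets, $\sZ(K\sqcup K')$ is the product of $\sZ(K)$ and $\sZ(K')$ under union of links. Indeed, the space of maps is a product, and since the two kinds of maps cannot meet, one may use the product of two perturbations.
\item[(C4)] Applying $\mathrm{fg}$ on $L_i$ gives the count for $L\setminus L_i$. Indeed, it retains exactly the solutions with no boundary on $L_i$, and ignores their linking with $L_i$.
\item[(C5)] Changing the spin structure on $L_i$ changes the sign of $u$ by $(-1)^j$, where $j$ is the class of its boundary in $H_1(L_i)=\Z$ \cite[Chapter 8]{FOOO}.
\end{itemize}

\subsection{Coordinates and linking near the skeleton}\label{s:coord}
Let $L_i$ have meridian $m=\nu-\nu'$, where $\nu$ and $\nu'$ rotate the two normal directions of the edge, and let $l$ be any longitude. Then $(l,\nu,\nu')$ is a basis of the lattice of the 3-torus. Let $s,y_1,y_2$ be the corresponding Hamiltonians, normalized to vanish on the core. They give symplectic coordinates $(s,\alpha,p_1',p_2')\in\R\times S^1\times\C^2$ near the open edge, with $y_j=|p_j'|^2/2$ and $L_i=\{s=0,\ p_2'=e^{i\vartheta_i}\bar p_1'\}$. After a unitary change of the last two coordinates to $p=(p_1,p_2)$,
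\[
L_i=\{s=0,\ p\in\R^2\}.
\]
The segment $e_i^\pm$ lies on the side $\pm s\ge0$, and $\partial\Sigma_{e_i^-}$ runs along $l$. On a thin neighborhood $U$ of $\Sigma$ we have the \emph{standard} linking data
\begin{equation}\label{eq:std}
\xi=\frac{\partial}{\partial\re p_1},\qquad\{s=0,\ p\in\Pi\},\quad\text{where }\Pi=\{\im p_2=0\}.
\end{equation}
The two halves of this chain are oriented to have boundary $2L_i$. The vector field gives the blackboard framing for $l$.

For arbitrary linking data, define the monomial $x_e$ in $Q$ and the $a_i$ by
\begin{equation}\label{eq:x}
Q^{[\Sigma_e]}\operatorname{wt}(\Sigma_e)=x_e\cdot\langle\partial\Sigma_e\text{ framed by the longitudes}\rangle .
\end{equation}
The group $H_2(U,L\cap U)$ is free on the classes $[\Sigma_e]$, so a map to $U$ has a degree $d=(d_e)$.

\begin{lemma}\label{l:link}
Fix linking data in general position, and let $U$ be thin enough. For a map $u$ to $U$ of degree $d$, holomorphic along its boundary and in general position,
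\[
Q^{[u]}\operatorname{wt}(u)=\prod_ex_e^{d_e}\cdot\operatorname{wt}_{\mathrm{std}}(u),
\]
where $\operatorname{wt}_{\mathrm{std}}$ is the weight for the standard data.
\end{lemma}

\begin{proof}
By general position, the zeros of $\xi$ and the interiors of the chains miss the cores, hence miss $L\cap U$. Any two nowhere vanishing vector fields on a solid torus are homotopic through such fields. Deforming $\xi$, and the chains along with it, does not change $\operatorname{wt}(u)$ \cite[Section 2]{SoB}. So we may assume that $\xi$ and the chains are standard near $L\cap U$.

The difference between the $i$th chain and the standard one is then a locally finite cycle in $U\setminus L$. Intersection with it is a homomorphism on $H_2(U,L\cap U)$. The only other term in the linking number of \cite{SoB} is the intersection of $\partial u$ with a 2-chain in $L$ whose boundary misses $U$, and this is also a homomorphism. Thus the ratio of the two weights is a character of $H_2(U,L\cap U)$. We identify it by evaluating on the $\Sigma_e$.
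\end{proof}

The series $\sZ(\Sigma)$ and $\sZ(\pi)$ will be counts for the standard data, with $\prod x_e^{d_e}$ recording the degree.

\section{Gluing from change of longitude (proof of Theorem \ref{t:glue})}

In this section and the next we assume Theorem \ref{t:local} and Proposition \ref{p:leading}.

\begin{proof}[Proof of Theorem \ref{t:glue}]
Fix $d$. By Proposition \ref{p:leading} and (S2), $\sZ(\Sigma)_d$ lies in $V_d$. Its component in $V_d^{\mathrm{top}}$ is obtained from $(\prod\sZ(\pi))_d$ by the stated replacement. It remains to show that its component in $V_d^{\mathrm{low}}$ vanishes. Write
\[
\sZ(\Sigma)_d=\sum c_{\lambda,\mu}\bigotimes_j\sW_{\lambda_j,\bar\mu_j},\qquad c_{\lambda,\mu}\in\kk .
\]

Fix $i$, and replace the longitude $l$ of $L_i$ by $l+m$, keeping the spin structure. Use primes for the new objects. The new standard data give one extra twist to the boundaries of both $\Sigma_{e_i^-}$ and $\Sigma_{e_i^+}$. So by Lemma \ref{l:link},
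\[
\sZ'(\Sigma)_d=a_i^{d_i^-+d_i^+}\,\sZ(\Sigma)_d .
\]
On the other hand, Proposition \ref{p:leading} applies to the new longitude. With (S3) it gives
\[
\sZ'(\Sigma)_d=\sum c'_{\lambda,\mu}\,a_i^{|\lambda_i|+|\mu_i|}\,q^{(\kappa(\lambda_i)+\kappa(\mu_i))/2}\bigotimes_j\sW_{\lambda_j,\bar\mu_j},\qquad c'_{\lambda,\mu}\in\kk .
\]
Compare powers of $a_i$, using the linear independence from Section \ref{s:skein}. We find that $c_{\lambda,\mu}\ne0$ forces $|\lambda_i|+|\mu_i|=d_i^-+d_i^+$, that is, $t_i=0$. This holds for every $i$.
\end{proof}

\section{The formula from gluing (proof of Theorem \ref{t:main})}

We evaluate the two kinds of pieces, with the conventions of the introduction.

\begin{lemma}\label{l:vertex}
For the piece $\pi$ at a vertex, with segments $e_1,e_2,e_3$,
\[
\sZ(\pi)=\sum\cT_{\mu_1,\mu_2,\mu_3}\bigotimes_{k=1}^3x_{e_k}^{|\mu_k|}\,\mathsf{Y}_k .
\]
Here $\mathsf{Y}_k=\sW_{\mu_k,\emptyset}$ if $e_k$ leaves the vertex. If $e_k$ enters it, on an edge with integer $n$, then $\mathsf{Y}_k=(-1)^{n|\mu_k|}q^{n\kappa(\mu_k)/2}\,\sW_{\emptyset,\bar\mu_k}$.
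\end{lemma}

\begin{proof}
The germ along $\pi$ is that of three branes in $\C^3$. The linking data of \cite{ELS} give each of the three disks the weight $\sW_{\square,\emptyset}$, with no power of $a$. So if all three edges leave the vertex, the lemma is \eqref{eq:ELS} combined with Theorem \ref{t:local} for $\C^3$.

For an entering edge we must convert from the conventions of the chart to those of the brane. The chart assigns $(-m,-l-nm)$. This basis of $H_1(T)$ has the same orientation as $(m,l)$, so the two orientations of the brane agree. By (S1) and (S3), the element $\sW_{\mu,\emptyset}$ of the chart equals $a^{n|\mu|}q^{n\kappa(\mu)/2}\,\sW_{\emptyset,\bar\mu}$. By Lemma \ref{l:link}, passing to the standard linking data for $l$ removes the factor $a^{n|\mu|}$.

Finally, each chart chooses the spin structure which has a prescribed type on its own longitude, the same type for all charts and legs. A spin structure on the solid torus has opposite types on $l$ and $l+m$. So the two choices agree exactly when $n$ is even, and (C5) gives the sign $(-1)^{n|\mu|}$.
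\end{proof}

The next formula is a form of the multiple cover formula for the annulus \cite{colored}. We derive it from Theorem \ref{t:glue}, which also fixes the signs.

\begin{lemma}\label{l:annulus}
For the annulus $\pi=\Sigma_e$ between consecutive branes on an edge,
\[
\sZ(\pi)=\sum_\lambda(-x_e)^{|\lambda|}\,\sW_{\emptyset,\overline{\lambda^t}}\otimes\sW_{\lambda,\emptyset}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{p:leading}(a), $\sZ(\pi)=\sum_{|\mu|=|\lambda|}M_{\mu,\lambda}\,x_e^{|\lambda|}\,\sW_{\emptyset,\bar\mu}\otimes\sW_{\lambda,\emptyset}$ with $M_{\mu,\lambda}\in\kk$. The germ along $\pi$ also occurs between two branes on the first leg of $\C^3$. Add one brane on each of the other legs, apply Theorem \ref{t:glue}, and forget the inner brane on the first leg. By (C4) the result is the count for three branes. So \eqref{eq:fg} and Lemma \ref{l:vertex} give
\[
\sum_\eta(-1)^{|\eta|}\,\cT_{\eta,\nu,\emptyset}\,M_{\eta^t,\lambda}=\cT_{\lambda,\nu,\emptyset}\qquad\text{for all }\lambda,\nu.
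\]
It suffices to show that the functions $\nu\mapsto\cT_{\eta,\nu,\emptyset}$ are linearly independent. By \eqref{eq:C}, they equal $\pm s_{\eta^t}(q^{\nu+\rho})$ times a nonzero factor depending only on $\nu$. For $\nu$ with at most $r$ rows, the power sums of $q^{\nu+\rho}$ differ by constants from those of the $r$ numbers $q^{\nu_j-j+1/2}$. These $r$-tuples are Zariski dense, and the first $r$ power sums in $r$ variables are algebraically independent. Hence a symmetric function which vanishes at every $q^{\nu+\rho}$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:local} it suffices to compute $\sZ(\Sigma)$. Suppose first that every edge carries a brane. Insert Lemmas \ref{l:vertex} and \ref{l:annulus} into Theorem \ref{t:glue}, and write $\mu_k=\lambda_e^t$ on a segment $e$ which enters a vertex. The scalar in $\mathsf{Y}_k$ becomes $(-1)^{|\lambda_e|}\mathcal{F}_e$, and we obtain \eqref{eq:main}.

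In general, add a brane to each edge which has none, and remove it again by (C4). By \eqref{eq:fg},
\[
\mathrm{fg}\big((-1)^{|\mu|}\,\sW_{\lambda,\overline{\mu^t}}\big)=\delta_{\lambda,\mu}.
\]
So the two segments at an added brane receive the same color and merge into one. This gives \eqref{eq:main} for $L$.
\end{proof}

\section{Localization from a holomorphic 2-form (proof of Theorem \ref{t:local})}

\subsection{Toric complex structures}
Let $P$ be the moment polyhedron of $X$, defined by inequalities $\ell_k\ge0$ with primitive normals $\nu_k$. There is an integral covector $\delta$ with $\delta(\nu_k)=1$ for all $k$, and $\ft=\ker\delta$. In action-angle coordinates, $\omega=\sum dy_j\wedge d\varphi_j$. Consider a function
\[
g=\tfrac12\sum\ell_k\log\ell_k+(\text{smooth})
\]
whose Hessian is positive definite on the interior of each face of $P$. It defines an invariant compatible complex structure $J$, with holomorphic coordinates $\nabla g+i\varphi$ on the open orbit \cite{Guillemin,Abreu}. We call $J$ \emph{toric}. We have $w=\exp\delta(\nabla g+i\varphi)$, so $\arg w$ and the branes do not depend on $g$.

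On all of $X$ we take the smooth term to have compact support. On an invariant open subset we allow $g$ to be defined only locally, up to affine functions of $\Phi$; this affects neither $J$ nor $w$. In both cases the allowed $g$ form a convex set.

\begin{lemma}\label{l:product}
For any choice of longitudes, there is a toric $J$ which near each core is the product of a rotation invariant structure on the $(s,\alpha)$-annulus and the standard structure on $\C^2$.
\end{lemma}

\begin{proof}
Near a core, write $g=\frac12\sum y_j\log y_j+k(s,y)$, and put
\[
r=k(s,y)-k(s,0)-\sum y_j\,\partial_{y_j}k(0,0).
\]
Then $r(s,0)=0$ and $dr(0,0)=0$. Use the variables $(s/\epsilon,y/\epsilon^2)$ on the box $|s|\le\epsilon$, $0\le y_j\le\epsilon^2$. In these variables $r$ is $O(\epsilon^3)$ in $C^2$, while the Hessian of $g$ on each face is bounded below by a positive multiple of $\epsilon^2$. Let $b$ be a fixed cutoff function of these variables, equal to $1$ near $0$. For small $\epsilon$ the function $g-br$ is allowed. Near the core it equals $\frac12\sum y_j\log y_j+k(s,0)$ up to a linear term.
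\end{proof}

\subsection{The deformation}
Let all phases be zero, and let $J$ be toric on an invariant open set $U$. Fix $V\in\ft$ generating a dense subgroup of $T$. Put $H=\langle\Phi,V\rangle$, so that $\iota_V\omega=-dH$. Choose a real covector $c$ with $c(V)=0$ which is not proportional to $\delta$, and set
\[
\beta=\re\big(w\;d\,c(\nabla g+i\varphi)\big),\qquad\Theta=d\beta .
\]
In a chart, $\beta$ is the real part of $z_1z_2z_3\sum c_j\,dz_j/z_j$, and $\Theta$ is the real part of a nonzero multiple of $\iota_V(dz_1\wedge dz_2\wedge dz_3)$. So both are smooth and $\beta(V)=\beta(JV)=0$. Away from the fixed points, $\ker\Theta$ is spanned by $V$ and $JV$. On $L_i$ we have $\beta=w\;d\,c(\nabla g)$, which is pulled back from the ray $L_i/T$. Therefore $\beta|_L$ is exact.

Let $f\ge0$ be a smooth function on $U$ which is $T$-invariant and locally a function of $H$. Write $df=f'dH$, and put $\omega^f=\omega+d(f\beta)$. This form vanishes on $L$ and has the same relative periods as $\omega$.

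\begin{lemma}\label{l:Jf}
The form $\omega^f$ is symplectic. It has a compatible almost complex structure $J^f$, depending smoothly on $(J,f)$, such that:
\begin{itemize}
\item[(a)] $J^f=J$ at points where $f=0$, and on $\ker\Theta$ everywhere;
\item[(b)] $\Theta(Y,J^fY)\ge0$ for all tangent vectors $Y$, with equality only if $f=0$ or $Y\in\ker\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the metric $\omega(\cdot,J\cdot)$ to write $\Theta=\langle A\,\cdot,\cdot\rangle$. Then $A$ is skew and anticommutes with $J$. So $M=(1-f^2A^2)^{-1/4}$ is positive and commutes with $A$ and $J$. The operator $J_0=(J+fA)M^2$ is the orthogonal part of the invertible skew operator $J+fA$. It is therefore an almost complex structure compatible with the nondegenerate form $\omega_0=\omega+f\Theta$. Since $\Theta(Y,JY)=0$ for all $Y$,
\[
\Theta(Y,J_0Y)=\langle AMY,(J+fA)MY\rangle=f\,|AMY|^2 .
\]
The form $\omega_0$ need not be closed, and we correct this by the shear $G(Y)=Y+f'\beta(Y)V$. It is invertible, fixes $\ker\Theta$ and preserves $\Theta$. As $\iota_V\omega_0=-dH$,
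\[
G^*\omega_0=\omega_0+f'dH\wedge\beta=\omega^f .
\]
Take $J^f=G^{-1}J_0G$. Where $f=0$ we have $f'=0$, so (a) and (b) follow.
\end{proof}

Let $\Sigma^\infty\supset\Sigma$ be the union of all the invariant curves which lie over the edges of $\Gamma$. Their tangent planes lie in $\ker\Theta$, so they are $J^f$-holomorphic.

\begin{lemma}\label{l:skeleton}
Let $u\colon(S,\partial S)\to(U,L)$ be $J^f$-holomorphic, with no constant components.
\begin{itemize}
\item[(a)] If $S$ is compact, then $u^*\Theta=0$.
\item[(b)] If $u^*\Theta=0$ and $u$ is proper over $\{f>0\}$, then $u(S)\cap\{f>0\}\subset\Sigma^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{l:Jf}, $u^*\Theta\ge0$. For compact $S$ its integral is $\int_{\partial S}u^*\beta=0$, which gives (a).

In (b), the image of $du$ lies in $\ker\Theta$ wherever $f>0$. Suppose that $u(x)\in\{f>0\}\setminus\Sigma^\infty$. Since $dH(JV)\ne0$, we may move $x$ so that $H(u(x))$ is a regular value of $H\circ u$, different from the values of $H$ on the branes. Follow the level curve of $H\circ u$ through $x$. Its image is tangent to $\ker\Theta\cap\ker dH=\R V$, so it stays in the orbit $T\cdot u(x)$, on which $f$ is a positive constant. By properness the level curve is a circle, and $u$ immerses this circle in a flow line of $V$. But the orbit is two dimensional, so the flow line is a copy of $\R$. This is a contradiction.
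\end{proof}

\subsection{Proof of Theorem \ref{t:local}}
For (a), take $f$ to be a positive constant. By Lemma \ref{l:skeleton} every curve lies in $\Sigma^\infty$. By the maximum principle it does not enter an unbounded segment, so it lies in $\Sigma$. Thus the moduli spaces are compact, and every compact neighborhood $K$ of $\Sigma$ is isolating. Define $\sZ(\Sigma)$ as the count in a thin $K$ for the standard linking data. By (C1), (C2) and Lemma \ref{l:link}, it specializes to the count in $X$.

The argument applies to any toric $J$ defined near $\Sigma$, and these form a connected family. So by (C1), $\sZ(\Sigma)$ does not depend on $J$, $V$, $c$ or $f$, once we note how to vary $V$. Given $V$, the dependence on $J$ and $f$ is trivial by what was just said, and we fix $V$ and $c$ as functions on the torus throughout. When two germs are identified by an isomorphism of tori, we must compare two choices of $(V,c)$; this is done at the end of the section. The same definitions apply to a piece $\pi$, since curves in a thin neighborhood of $\pi$ cannot pass beyond its boundary circles.

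For (b), first let the phases be arbitrary and $J$ toric on $X$. For a connected curve $u$, the function $w\circ u$ is holomorphic with boundary values in a union of rays. No bounded region is enclosed by these rays, so $w\circ u$ is constant by the open mapping theorem.

Next, the map $X\to\operatorname{Spec}\C[X]$ is proper. Our hypothesis on $\Gamma$ says that the target has at most an isolated singularity, so all closed curves lie in one compact fiber. On a connected curve with boundary, regular functions are bounded by their boundary values. Hence all curves with $|w|\le1$ lie in the interior of a compact set $K_1$. This set can be chosen uniformly for all phases and for compact families of $J$.

Consider a curve in a fiber with $w\ne0$. The fiber is a complex 2-torus with coordinates $t+i\varphi$, where $t\in\ft$. Each brane which meets it does so in a torus $\{t=t_i\}$. Let $n_i\in H_1(T)$ be the class of the boundary on $L_i$, so that $\sum n_i=0$. The curve has area $2\pi\sum\langle t_i,n_i\rangle$ for a flat metric, so not all $n_i$ vanish. Moreover, the imaginary part of the invariant holomorphic area form is the differential of $\det(t,d\varphi)$, and it vanishes on the curve. Hence
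\begin{equation}\label{eq:det}
\sum_i\det(t_i,n_i)=0 .
\end{equation}

For distinct phases only one brane meets the fiber, so there are no such curves. Thus all curves lie in $K_1\cap\{w=0\}$. The moduli spaces are compact, and the count does not depend on the toric $J$.

The set $L_i\cap\{|w|=1\}$ is one $T$-orbit, because $\delta(\nabla g)$ increases strictly from $-\infty$ to $\infty$ along the ray of $L_i$. On it $t_i=\nabla g$, independently of the phase. By changing $g$ near the corresponding points of $P$, we can move these $t_i$ independently in all directions of $\ft$. Choose them so that \eqref{eq:det} has no nonzero integer solution. Then no curve has $|w|=1$, and
\[
K=K_1\cap\{|w|\le1\}
\]
is isolating for all phases.

Now rotate the phases to zero. This is done by Hamiltonian isotopies which commute with $T$ and fix $\Sigma$: for $L_i$ use $y_1\psi(\Phi)$, where $\psi$ is a bump function at $r_i$. By (C1), $\sZ(K)$ is unchanged. Finally, $K$ remains isolating for $J^f$ when the constant $f$ is small, and all $J^f$-curves lie in $\Sigma\subset K$. This proves (b).

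It remains to remove the dependence on $(V,c)$ in (a). The comparison just made, with $K$ isolating for the undeformed $J$, is valid for every $(V,c)$. So the specialization of $\sZ(\Sigma)$ is independent of $(V,c)$ whenever the hypothesis of (b) holds. Both kinds of pieces occur in $\C^3$: a vertex piece as the whole of $\Sigma$ for three branes, where the classes $[\Sigma_e]$ are independent in $H_2(\C^3,L)$. Hence $\sZ(\pi)$ is independent of $(V,c)$ for vertex pieces. The proofs of Proposition \ref{p:leading}, Theorem \ref{t:glue} and Lemma \ref{l:annulus} are carried out for one fixed $(V,c)$, which for an annulus we transport to $\C^3$ along with the germ. They give values for annular pieces, and then for $\sZ(\Sigma)$, which do not involve $(V,c)$. Thus those proofs use independence of $(V,c)$ only for vertex pieces, and they yield it in general. \qed

\section{Leading terms from neck stretching (proof of Proposition \ref{p:leading})}

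Throughout this section every edge carries a brane and all phases are zero. We fix $(V,c)$, the longitudes, and the bounds on area and topological type.

\subsection{The necks}
Take $J$ as in Lemma \ref{l:product}. Choose a thin invariant neighborhood $U$ of $\Sigma$, and a compact invariant neighborhood $K\subset U$ of $\Sigma$. We arrange that near each core, for $|s|\le3\epsilon$, the structure $J$ is a product, and $U$ and $K$ are the products of the annulus with a ball $B\subset\C^2$ and with a smaller closed ball. The region $|s|\le\epsilon$ is the \emph{neck}. Let $U^\circ$ be the closure of the complement of the necks.

Near a core, $H$ equals $c_1s+c_2(y_1-y_2)$ plus a constant, with $c_1\ne0$. So if $B$ is small, we can choose $f$ to be a function of $H$ in these product regions, and $1$ elsewhere, with
\[
\{|s|\le\epsilon\}\subset\operatorname{int}\{f=0\},\qquad\{f=0\}\subset\{|s|<2\epsilon\}.
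\]

Let $k(s)$ be the part of $g$ which depends on $s$. Then $\zeta=\sigma+i\alpha$, with $\sigma=k'(s)-k'(0)$, is a holomorphic coordinate on the annulus. We will repeatedly use the following observations about a holomorphic map to a product region with boundary on $L$. The function $\sigma$ is harmonic and vanishes on the boundary. The function $p$ extends across the boundary by Schwarz reflection. So $|p|$, and $|h(p)|$ for any real polynomial $h$, obey the maximum principle also at points on $L$. In particular, no curve is contained in a product region.

Increase $k''$ inside $(-\epsilon,\epsilon)$ until $\sigma$ has range $[-R,R]$ on each neck. This gives toric structures on $U$ for all large $R$, and does not change $\omega^f$. Let $\cJ$ be the space of $\omega^f$-compatible almost complex structures on $U$ which agree with $J^f$ on $\{f=0\}$. For $I\in\cJ$, write $I_R$ for the result of stretching the necks in this way.

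Every component of a curve meets $\{f>0\}$. So by Lemma \ref{l:skeleton} and unique continuation, all curves for $J^f_R$ lie in $\Sigma$. The same holds while we stretch, and while we deform $f$ linearly to a positive constant. Hence $J^f_R$ computes $\sZ(\Sigma)$ and the $\sZ(\pi)$.

\subsection{Limits of curves}
Form $\widehat U$ by attaching to $U^\circ$, at both ends of each neck, a cap $\{|\tau|\le1\}\times B$. Here $\tau=e^{\pm\zeta-R}$ at the end $\sigma=\pm R$. Let $D_i^\pm\cong B$ be the divisors $\tau=0$, and $D$ their union. Each $I\in\cJ$ extends to $\widehat U$ by the product structure on the caps. A closed curve in $\widehat U$ has no nonconstant component in a cap or in the adjacent product region, so each such component meets $\{f>0\}$.

For a closed curve $C\subset\widehat U$, put $Y_i^\pm=C\cap D_i^\pm$, a finite subset of $B$. Call $C$ \emph{balanced} if
\[
Y_i^+\setminus\R^2=Y_i^-\setminus\R^2\qquad\text{for all }i.
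\]

\begin{lemma}\label{l:limit}
Let $I_n\to I$ in $\cJ$ and $R_n\to\infty$. Let $u_n$ be $(I_n)_{R_n}$-holomorphic curves in $K$ with smooth connected domains. After passing to a subsequence, there is a closed balanced $I$-holomorphic curve $C\subset\widehat U$ with the following properties.
\begin{itemize}
\item[(a)] On compact subsets of $\widehat U\setminus D$, the $u_n$ converge to $C$, with positive multiplicities.
\item[(b)] The set of values of $p\circ u_n$ on the slice $\sigma=\pm R_n/2$ of the $i$th neck converges to $Y_i^\pm$.
\item[(c)] On each component of the part of $u_n$ with $|\sigma|\le R_n/2$ in the $i$th neck, $p\circ u_n$ is within $o(1)$ of one point of $Y_i^-\cup Y_i^+$, uniformly over the components.
\end{itemize}
\end{lemma}

\begin{proof}
Over a half neck $0<\pm\sigma<R_n$, the map $\zeta\circ u_n$ is a branched cover of the cylinder. Its degree is $d_i^\pm$, and is bounded by the area divided by $2\pi\epsilon$. For a polynomial $h$ on $\C^2$, the sum of $h(p)$ over the fibers is a holomorphic function on the cylinder, bounded independently of $n$. By its Laurent expansion, it differs from a constant by $O(e^{-|\sigma|}+e^{|\sigma|-R_n})$ for $1\le|\sigma|\le R_n-1$.

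Along a subsequence these functions therefore converge to holomorphic functions of $\tau$ on the disk, and their values at $|\sigma|=R_n/2$ converge to the values at $\tau=0$. Finitely many such sums determine the fiber. So the limits define an analytic curve in the cap, and (b) holds for it.

On $U^\circ$, enlarged by collars of fixed length, the curves have bounded area and genus and no boundary on $L$. Target-local Gromov compactness \cite{Fish} says that such a sequence subconverges on the complement of a small neighborhood of the ends of the collars. This limit and the curves in the caps together form $C$, and (a) holds.

Put $Y=Y_i^-\cup Y_i^+$, and choose finitely many real polynomials $h$ with common zero set $Y\cup\overline Y$. On the part $|\sigma|\le R_n/2$, each $|h\circ p\circ u_n|$ is largest on the two end slices, where it tends to zero by (b). So each component of this part is close to one point of $Y\cup\overline Y$. The component reaches an end slice, so that point lies in $Y$. This proves (c).

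If the point is not real, the component has no boundary on $L$. It then covers the whole cylinder and reaches both slices. Hence $C$ is balanced.
\end{proof}

\begin{lemma}\label{l:isolating}
There are a path connected neighborhood $\mathcal{N}$ of $J^f$ in $\cJ$ and a number $R_0$ such that $K$ is isolating for $I_R$ whenever $I\in\mathcal{N}$ and $R\ge R_0$.
\end{lemma}

\begin{proof}
Otherwise there are curves $u_n$ as in Lemma \ref{l:limit}, with $I=J^f$, which meet $\partial K$. By the maximum principle for $|p|$ in the necks, they meet $\partial K\cap U^\circ$, and so does the limit $C$.

Let $\Theta_n$ be the form $\Theta$ of the toric structure stretched to length $R_n$. On $U^\circ$, and on the caps in the coordinates $(\tau,p)$, it does not depend on $n$. By Stokes' theorem $\int u_n^*\Theta_n=0$. The integrand vanishes where $f=0$, since $u_n$ is holomorphic there for the toric structure. So we may multiply it by a cutoff function equal to $1$ on $U^\circ$ and pass to the limit. We find that the integral of $\Theta$ over $C\cap U^\circ$, with multiplicities, is zero. Its integrand is nonnegative by Lemma \ref{l:Jf}, and hence vanishes.

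By Lemma \ref{l:skeleton}(b) and unique continuation, each component of $C$ is a component of the closure of $\Sigma^\infty$ in $\widehat U$. The compact components of this closure come from the $\Sigma_e$, and they miss $\partial K\cap U^\circ$. This is a contradiction.
\end{proof}

\subsection{General position}
Recall the real hyperplane $\Pi\supset\R^2$ from \eqref{eq:std}.

\begin{lemma}\label{l:generic}
For generic $I\in\cJ$ there are only countably many closed balanced curves in $\widehat U$, possibly disconnected and considered as subsets. For each of them and each $i$,
\[
Y_i^+\cap Y_i^-\cap\R^2=\emptyset,\qquad Y_i^\pm\cap(\Pi\setminus\R^2)=\emptyset .
\]
\end{lemma}

\begin{proof}
Parametrize the curve by a simple map from a smooth, possibly disconnected, surface. The holomorphic volume form has simple poles along $D$, so $c_1(\widehat U)$ is dual to $D$. In complex dimension three, simple maps which meet $D$ at $r$ points with prescribed orders therefore have expected real dimension
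\[
2c_1\cdot[C]-2D\cdot[C]+2r=2r,
\]
whatever the genus. Every component has injective points in $\{f>0\}$, where $I$ is unconstrained. So for generic $I$ these spaces are manifolds of dimension $2r$, and the evaluation maps to $B^r$ are transverse to any given countable family of submanifolds; see \cite[Section 6]{CM}, \cite{IP} and \cite[Section 3.4]{MS}.

Group the $r$ points according to their neck and their value of $p$. For a group of $j$ points, having a common value is a condition of codimension $4(j-1)+b$. Here $b=0$, $1$ or $2$ according as the value lies in $B\setminus\Pi$, in $\Pi\setminus\R^2$ or in $\R^2$. Curves with a given pattern thus form a manifold of dimension
\[
\sum_{\mathrm{groups}}(4-2j-b).
\]
For a balanced curve, $j\ge2$ whenever $b\le1$, so no summand is positive. If the manifold is nonempty, every summand vanishes, and each group has $(j,b)=(2,0)$ or $(1,2)$. This gives both displayed conditions. It also shows that the manifold has dimension zero, so it is countable.
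\end{proof}

From now on fix $I\in\mathcal{N}$ as in Lemma \ref{l:generic}.

\begin{lemma}\label{l:separate}
For each neck there are open sets $B^-,B^0,B^+\subset\C^2$ with disjoint closures, with the following properties.
\begin{itemize}
\item[(a)] $B^0$ is disjoint from $\Pi$. There are finitely many disjoint open squares in $\R^2$ which cover $(B^-\cup B^+)\cap\R^2$, and none of them meets both $B^-$ and $B^+$.
\item[(b)] For large $R$, the part with $|\sigma|\le1$ of any $I_R$-holomorphic curve in $K$ lies over $B^-\cup B^0\cup B^+$. Over $B^\pm$ it satisfies $\pm\sigma\ge0$, with equality only at points of $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A^\pm$ be the set of limit points, as $R\to\infty$, of the values of $p$ on the slice $\sigma=\pm R/2$ of $I_R$-holomorphic curves in $K$. This set is compact. By Lemma \ref{l:limit}, it is the union of the sets $Y^\pm$ of all limit curves. The union of two balanced curves is balanced, so Lemma \ref{l:generic} applies to pairs of limit curves. It shows that $A^\pm$ is countable, that
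\[
A^0:=A^+\cap A^-=A^+\setminus\R^2=A^-\setminus\R^2,
\]
and that $A^0$ misses $\Pi$. So $A^-\cap\R^2$, $A^0$ and $A^+\cap\R^2$ are disjoint compact sets. Choose a fine square grid in $\R^2$ whose lines avoid the countable set $(A^-\cup A^+)\cap\R^2$. Sufficiently small neighborhoods $B^-,B^0,B^+$ of the three sets then satisfy (a), and $B^\pm$ has positive distance from $A^\mp$.

By Lemma \ref{l:limit}(c), for large $R$ each component of the part $|\sigma|\le R/2$ of a curve lies over one of the three sets. A component over $B^+$ cannot reach $\sigma=-R/2$. So the harmonic function $\sigma$ is nonnegative on its boundary, and positive somewhere. By the strong maximum principle it vanishes only on the boundary in $L$. The case of $B^-$ is the same. Finally, the image of a stable map is the union of the images of its nonconstant components.
\end{proof}

\subsection{Proof of Proposition \ref{p:leading}}
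Fix a degree $d$ and an integer $k$, choose the bounds accordingly, and take $R\ge R_0$ as in Lemma \ref{l:separate}. By Lemma \ref{l:isolating}, $K$ is isolating along a path from $J^f_R$ to $I_R$. So modulo $z^{k+1}\Sk^\circ$, we can compute $\sZ(\Sigma)_d$ from the bare solutions $u$, with $-\chi\le k$, of a small perturbation of the equation for $I_R$.

We first describe the weight of such a solution. By (C2), its part near $\sigma=0$ lies over $B^-\cup B^0\cup B^+$. The part over $B^0$ misses both $L$ and the 4-chain. Its degree $t_i$ over the cylinder equals that of a nearby holomorphic curve. So $t_i\ge0$, with equality only if this part is empty.

The union of all holomorphic curves in $K$ is compact, and its points over $B^+$ with $-1\le\sigma\le0$ lie on $L$. So for a small enough perturbation, the points of $u$ over $B^+$ with $-\frac12\le\sigma\le0$ have $\sigma>-\frac12$ and lie in the neighborhood of $L$ where the perturbation vanishes. Near these points $\sigma\circ u$ is harmonic. It is not identically zero on a component, because $u$ is bare. By the maximum principle $\sigma\circ u\ge0$, with equality only on the boundary. By Hopf's lemma, $\alpha\circ u$ is strictly decreasing along that boundary. The same argument applies over $B^-$, with the signs reversed.

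Thus the interior of $u$ misses the standard 4-chains, and all its linking numbers vanish. Its boundary in $L_i$ consists of closed braids, with blackboard framing, lying over the disjoint squares of Lemma \ref{l:separate}. Those over $B^-$ have $d_i^--t_i$ strands in total and run along $l$. Those over $B^+$ have $d_i^+-t_i$ strands and run against $l$. By (S1), the factor of $\operatorname{wt}_{\mathrm{std}}(u)$ on $L_i$ is a $\kk$-linear combination of products
\begin{equation}\label{eq:shape}
\sW_{\lambda,\emptyset}\,\sW_{\emptyset,\bar\mu},\qquad|\lambda|=d_i^--t_i,\quad|\mu|=d_i^+-t_i .
\end{equation}
By (S2), the weight lies in $V_d^{\mathrm{low}}$ unless all $t_i$ vanish.

Next we count the solutions with all $t_i=0$. Cut $K$ along the slices $\sigma=0$. For a piece $\pi$, let $K_\pi$ be the part containing $\pi$, extended by the half necks on the far side of these slices. By the maximum principle, curves in $K_\pi$ do not pass beyond $\sigma=0$. So $K_\pi$ is isolating whenever $K$ is, and by (C1) its count for $I_R$ is $\sZ(\pi)$.

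By Lemma \ref{l:separate}, a connected curve has all $t_i=0$ exactly when it lies in some $K_\pi$. Curves in different $K_\pi$ are disjoint, since they could only meet at $\sigma=0$, where one lies over $B^-$ and the other over $B^+$. So we can shrink the $K_\pi$ to disjoint isolating sets which contain the same curves. The boundaries belonging to different pieces lie over different squares, so their union is their product in the skein algebra. By (C3), the solutions with all $t_i=0$ contribute $(\prod_\pi\sZ(\pi))_d$ modulo $z^{k+1}\Sk^\circ$.

We have shown that, for every $k$, the difference in (b) is congruent modulo $z^{k+1}\Sk^\circ$ to an element of $V_d^{\mathrm{low}}$. This space is finite dimensional over $\kk$, hence closed, and (b) follows. For (a), apply the same argument to the solutions in one $K_\pi$. For these, $t_i=0$ and only one of the two factors in \eqref{eq:shape} occurs on each brane. \qed

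\begin{thebibliography}{99}

\bibitem{Abreu} M.~Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. 35 (2003), 1--24.

\bibitem{AKMV} M.~Aganagic, A.~Klemm, M.~Mari\~no and C.~Vafa, \emph{The topological vertex}, Comm. Math. Phys. 254 (2005), 425--478.

\bibitem{AV} M.~Aganagic and C.~Vafa, \emph{Mirror symmetry, D-branes and counting holomorphic discs}, arXiv:hep-th/0012041.

\bibitem{CZ} Q.~Chen and S.~Zhu, \emph{Full colored HOMFLYPT invariants, composite invariants and congruent skein relation}, arXiv:1410.2211.

\bibitem{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. 5 (2007), 281--356.

\bibitem{ELN} T.~Ekholm, P.~Longhi and L.~Nakamura, \emph{The worldsheet skein D-module and basic curves on Lagrangian fillings of the Hopf link conormal}, arXiv:2407.09836.

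\bibitem{ELPS} T.~Ekholm, P.~Longhi, S.~Park and V.~Shende, \emph{Skein traces from curve counting}, arXiv:2510.19041.

\bibitem{ELS} T.~Ekholm, P.~Longhi and V.~Shende, \emph{The skein valued mirror of the topological vertex}, arXiv:2412.15454.

\bibitem{SoB} T.~Ekholm and V.~Shende, \emph{Skeins on branes}, arXiv:1901.08027.

\bibitem{unknot} T.~Ekholm and V.~Shende, \emph{Skein recursion for holomorphic curves and invariants of the unknot}, arXiv:2012.15366.

\bibitem{colored} T.~Ekholm and V.~Shende, \emph{Colored HOMFLYPT counts holomorphic curves}, arXiv:2101.00619.

\bibitem{ghost} T.~Ekholm and V.~Shende, \emph{Ghost bubble censorship}, arXiv:2212.05835.

\bibitem{bare} T.~Ekholm and V.~Shende, \emph{Counting bare curves}, arXiv:2406.00890.

\bibitem{FLYZ} B.~Fang, C.-C.~M.~Liu, S.~Yu and Z.~Zong, \emph{All-genus open mirror symmetry for toric Calabi-Yau 3-orbifolds with multiple branes}, arXiv:2609.12955.

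\bibitem{Fish} J.~W.~Fish, \emph{Target-local Gromov compactness}, Geom. Topol. 15 (2011), 765--826.

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{Guillemin} V.~Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.

\bibitem{GL} K.~Gupta and P.~Longhi, \emph{The topological vertex is finitely generated}, arXiv:2610.35719.

\bibitem{HM} R.~J.~Hadji and H.~R.~Morton, \emph{A basis for the full Homfly skein of the annulus}, Math. Proc. Cambridge Philos. Soc. 141 (2006), 81--100.

\bibitem{HS} M.~Hu and V.~Shende, \emph{Skein-valued mirror curves for toric CY3 strips}, arXiv:2512.07762.

\bibitem{IP} E.-N.~Ionel and T.~H.~Parker, \emph{Relative Gromov-Witten invariants}, Ann. of Math. 157 (2003), 45--96.

\bibitem{IPsum} E.-N.~Ionel and T.~H.~Parker, \emph{The symplectic sum formula for Gromov-Witten invariants}, Ann. of Math. 159 (2004), 935--1025.

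\bibitem{KL} Y.-H.~Kiem and J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013), 1025--1050.

\bibitem{Koike} K.~Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989), 57--86.

\bibitem{LP} J.~Lee and T.~H.~Parker, \emph{A structure theorem for the Gromov-Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007), 483--513.

\bibitem{LLLZ} J.~Li, C.-C.~M.~Liu, K.~Liu and J.~Zhou, \emph{A mathematical theory of the topological vertex}, Geom. Topol. 13 (2009), 527--621.

\bibitem{MOOP} D.~Maulik, A.~Oblomkov, A.~Okounkov and R.~Pandharipande, \emph{Gromov-Witten/Donaldson-Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011), 435--479.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

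\bibitem{MoSa} H.~Morton and P.~Samuelson, \emph{The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra}, Duke Math. J. 166 (2017), 801--854.

\bibitem{ORV} A.~Okounkov, N.~Reshetikhin and C.~Vafa, \emph{Quantum Calabi-Yau and classical crystals}, Progr. Math. 244 (2006), 597--618.

\bibitem{Parker} B.~Parker, \emph{Orientations for skein-valued curve counting}, arXiv:2610.41233.

\bibitem{Turaev} V.~G.~Turaev, \emph{The Conway and Kauffman modules of a solid torus}, Zap. Nauchn. Sem. LOMI 167 (1988), 79--89.

\end{thebibliography}

\end{document}
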